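\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\comb}{\text{\sffamily\slshape Comb}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\subseteq}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}

\begin{document}
\title{Combs and Hamilton cycles in directed expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kahn, Lubetzky and Wormald showed that a random graph of sufficiently large logarithmic degree contains a given spanning comb. We show that constant expansion is enough, with no randomness and even when edges are directed: for an absolute constant $C$, every directed $C$-expander contains every spanning comb, and also a directed Hamilton cycle. The last statement extends to digraphs the theorem of Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov that expanders are Hamiltonian, and gives a proof of that theorem without rotations.
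\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a digraph on a set $V$ of $n\ge 2$ vertices, with no loops but possibly with edges in both directions between two vertices. Write $N^+(X)$ and $N^-(X)$ for the sets of out- and in-neighbors of $X$ in $V\sm X$. Call $G$ a \emph{$C$-expander} if
\begin{itemize}
\item[(E1)] $|N^+(X)|,|N^-(X)|\ge C|X|$ whenever $|X|<n/(2C)$, and
\item[(E2)] there is an edge from $X$ to $Y$ whenever $X,Y$ are disjoint and $|X|,|Y|\ge n/(2C)$.
\end{itemize}
Our question is which spanning trees these conditions force when $C$ is a large constant.

(Graphs are included, with each edge taken in both directions; the definition is then that of \cite{DMMPS}. All trees will be rooted, with edges directed away from the root. Degrees and distances refer to the underlying undirected tree, and a \emph{leaf} is a vertex without children.)

The natural guess is the following.

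\begin{conjecture}\label{Conj}
For each $\Delta$ there is a $C$ such that every $n$-vertex $C$-expander contains every $n$-vertex tree of maximum degree at most $\Delta$.
\end{conjecture}

For fixed $C$, the standard examples of $C$-expanders are the random graph $\mathcal G(n,K\frac{\log n}{n})$ with $K$ large (with high probability), and $(n,d,\lambda)$-graphs with $d/\lambda$ a large constant. So Conjecture~\ref{Conj} says that expansion alone accounts for Montgomery's theorem \cite{Mon} on spanning trees in random graphs, which confirmed a conjecture of Kahn. (See \cite{CLZ} for a recent strengthening of that theorem.)

For graphs the problem goes back to Alon, Krivelevich and Sudakov \cite{AKS} and to Johannsen, Krivelevich and Samotij \cite{JKS}. Almost spanning trees are provided by \cite{FP,Hax}. For spanning trees, expansion $\exp(O(\sqrt{\log n}))$ suffices \cite{HY}, as does the spectral condition $d/\lambda\ge C\log^3 n$ \cite{HMMP}; see also the discussion in \cite{Wang}. With $C$ constant, the case of a path was settled by Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov \cite{DMMPS}, who showed that undirected $C$-expanders are Hamiltonian. Their proof uses P\'osa rotations, which reverse parts of a path and so are unavailable in digraphs. Earlier Hamiltonicity theorems for expanding digraphs assume, for example, linear degrees \cite{KOT}, or polylogarithmic degrees and stronger pseudorandomness \cite{FNNPS}.

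In random graphs the traditional test case was the \emph{comb}. For $k\mid n$, the tree $\comb_{n,k}$ has a spine, which is a path on $n/k$ vertices starting at the root, and each vertex of the spine begins a path on $k$ vertices, these paths being disjoint. Kahn, Lubetzky and Wormald \cite{KLW,KLW2} found combs in $\mathcal G(n,K\frac{\log n}n)$, using different methods for small and large $k$, and Montgomery \cite{MonC} determined the sharp threshold. We settle the same test case for expanders.

\begin{theorem}\label{T1}
There is an absolute constant $C$ such that every $n$-vertex $C$-expander contains a directed Hamilton cycle and, for every $k\mid n$, a copy of $\comb_{n,k}$.
\end{theorem}

We do not prove Conjecture~\ref{Conj} in full. The method does not reach, for instance, a long path with leaves attached at irregular intervals of length about $\sqrt{\log n}$. It does reach a good deal more than combs. Call a directed path in a tree \emph{bare} if each of its vertices other than the last has exactly one child, and \emph{pendant} if in addition its last vertex is a leaf.

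\begin{theorem}\label{T2}
For each $\Delta$ and $\eps>0$ there is a $C$ for which the following holds. Let $T$ be an $n$-vertex tree of maximum degree at most $\Delta$. Suppose that, for some $k$, it has at least $\eps n/k$ disjoint bare paths with $k$ vertices, and that either these paths are pendant or $k\ge\log^{51}n$. Then every $n$-vertex $C$-expander contains $T$.
\end{theorem}

\begin{theorem}\label{T3}
There is a $C$ such that every $n$-vertex $C$-expander contains every disjoint union of directed cycles that has $n$ vertices and no cycle shorter than $\min\{n,\log^{51}n\}$.
\end{theorem}

Theorem~\ref{T1} follows at once. For $k\ge2$ the comb has $n/k\ge \frac12 n/(k-1)$ disjoint pendant paths with $k-1$ vertices, and for $k=1$ it is a single pendant path. Theorem~\ref{T2} also covers trees with linearly many leaves, and all subdivisions, with comparable edge lengths, of bounded degree trees having no vertices of degree two.

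The idea is to set aside a small structure that can absorb whatever a greedy embedding leaves over. As in \cite{KLW}, Hall's Theorem arranges the leftover vertices in short paths between two known sets, but gives no control over which start is joined to which end. We then repeatedly halve the number of these paths and double their length, keeping the lengths exactly equal and the sets of ends known in advance. The main new ingredient is Lemma~\ref{switch}, which finds very sparse ``switches'' in an arbitrary expander.

Several other ingredients are borrowed. The greedy embedding is that of \cite{FP,FFP,Hax}, with the rollback used in \cite{Mon,DKN}. Lemma~\ref{cover} adapts Montgomery's covering argument \cite{Mon}, and Lemma~\ref{reserve} supplies what he calls matchmaker sets. The halving step uses the edge coloring behind the Bene\v s network \cite{Benes}, and switches are a form of superconcentrator \cite{Val}. The sorting step follows \cite{HMMP,DMMPS}, with a directed gadget resembling the absorbers of \cite{FNNPS}.

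\section{Proof of Theorems \ref{T2} and \ref{T3}}

If $C'\ge C\ge 2$ then a $C'$-expander is a $C$-expander, since (E2) gives $|N^\pm(X)|\ge n-n/C\ge n/2$ for $n/(2C')\le |X|<n/(2C)$. Also, a $C'$-expander with $n\le 2C'$ is complete. So we may take $C$ to be a constant that is large in terms of $\Delta$ and $\eps$, and $n$ to be large in terms of $C$. We assume $\Delta\ge2$ and $\eps\le1$; for Theorem~\ref{T3} take $\Delta=2$ and $\eps=1$. Set
\[
m=\lceil n/(2C)\rceil,\qquad \beta=(2\Delta)^{20},\qquad b=2\beta,\qquad z=100bm .
\]
Logarithms are natural unless marked otherwise, and constants implied by $O(\cdot)$ are absolute. Paths are directed unless another orientation is specified, and length means number of edges. Write $\Gamma^+(X)$ and $\Gamma^-(X)$ for the sets of all out- and in-neighbors of vertices of $X$. By (E1) and (E2),
\begin{equation}\label{exp}
|\Gamma^\pm(X)|\ge C|X|\ \text{ if } |X|<m,\qquad\quad |V\sm\Gamma^\pm(X)|<2m\ \text{ if } |X|\ge m .
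\end{equation}

\subsection{Tools}

A \emph{slot} is a pair $(v,+)$ or $(v,-)$ with $v\in V$. Its neighbors are the out-neighbors, respectively in-neighbors, of $v$. Fix $R\sub V$ and a \emph{capacity} $a\ge1$. An \emph{assignment} sends some vertices of $R$ to slots of which they are neighbors, with at most $a$ vertices sent to any one slot. The unassigned vertices of $R$ are \emph{free}. The \emph{surplus} of a set of slots is the number of its free neighbors minus its total unused capacity. The assignment is \emph{safe} if every set of at most $4m$ slots has nonnegative surplus.

\begin{lemma}\label{FP}
Suppose $|R|\ge 7am$ and $|\Gamma^\pm(X)\cap R|\ge 2a|X|$ whenever $|X|<m$.

{\rm (a)} The empty assignment is safe, and so is any restriction of a safe assignment.

{\rm (b)} If a safe assignment leaves at least $7am$ vertices free, then any slot with unused capacity can safely be assigned one more vertex.
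\end{lemma}

\begin{proof}
In any set of slots at least half have the same sign. So the empty assignment is safe, by the hypothesis if this half has fewer than $m$ members and by \eqref{exp} otherwise. Freeing a vertex decreases no surplus. This gives (a).

For (b), call a set of at most $4m$ slots \emph{tight} if its surplus is zero. By \eqref{exp}, a set of at least $2m$ slots has more than $7am-2m>4am$ free neighbors, so tight sets have fewer than $2m$ members. Since surplus is submodular, a union of tight sets is therefore tight. Assigning a free neighbor $u$ to the given slot $\xi$ is unsafe only if $u$ is a neighbor of a tight set not containing $\xi$. If this happens for every $u$, then the union of these tight sets, together with $\xi$, has negative surplus, which is impossible.
\end{proof}

\begin{lemma}\label{reserve}
There are disjoint sets $M_1,\ldots,M_4$, each of size at most $z$, such that $|\Gamma^\pm(X)\cap M_i|\ge 2b|X|$ for all $i$ and all $X$ with $|X|<m$.
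\end{lemma}

\begin{proof}
Take disjoint sets $W_1,\ldots,W_4$ of size $80bm$. We use Lemma~\ref{FP} with $R=V$ and $a=8b$. To \emph{serve} a slot is to assign it $8b$ vertices safely, and $Y$ denotes the current set of assigned vertices. Suppose there are $i$, a sign $\sigma$, and a set $X$ with $|X|<m$, such that no slot $(x,\sigma)$ with $x\in X$ has been served and
\[
|(\Gamma^\sigma(X)\cap W_i)\sm Y|<2b|X| .
\]
Then serve all these slots and give them the label $(i,\sigma)$. Repeat as long as possible.

No label is given to $m$ slots. For at the first time this happened, the corresponding set $X'$ would satisfy $m\le |X'|<2m$, and at most $9m$ slots would have been served in all. Then $|\Gamma^\sigma(X')\cap W_i|\le |Y|+2b|X'|\le 76bm$, contradicting \eqref{exp}.

At the end, let $M_i$ consist of $W_i\sm Y$ and $2b$ of the vertices assigned to each served slot, chosen disjointly for different $i$. Then $|M_i|\le z$. The expansion follows by considering the served and unserved slots of $X$ separately.
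\end{proof}

From now on $a=b$, the set $R$ contains $M_4$, and we maintain a safe assignment. Vertices that are not free are \emph{occupied}. By Lemma~\ref{FP}(b) we can \emph{grow} paths and trees, with any orientation, from occupied vertices into the free set. We can also obtain a \emph{fresh} vertex, by assigning a vertex to some empty slot and ignoring the edge. By Lemma~\ref{FP}(a) we can discard anything we have grown. Apart from temporary growth, no slot will ever receive more than $\Delta+20$ vertices, so there will always be unused capacity at least $\beta$.

\begin{lemma}\label{link}
Let $X,Y$ be disjoint sets of $x$ occupied vertices, and suppose $x\beta^j\ge m$ and $L\ge 2j+3$ for some integer $j\ge0$. Suppose at least $xL+10bm$ vertices are free. Then, for any prescribed orientation of a path of length $L$, there is such a path from a vertex of $X$ to a vertex of $Y$ whose internal vertices are free and can safely be assigned, each to a slot of a neighbor on the path.
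\end{lemma}

\noindent
We call this \emph{linking}. If $x\le n/200$, any $L\ge 2\log(n/x)$ satisfies the hypothesis for some $j$.

\begin{proof}
We may assume $x\le m$ and that $j$ is minimal. Following the prescribed orientation, grow a path of length $L-2j-2$ from each vertex of $X$ and a path of length one from each vertex of $Y$. From the end of each of these paths grow a complete $\beta$-ary tree of depth $j$. This uses at most $xL+4\beta m$ vertices and gives at least $m$ leaves on each side. By (E2) there is an edge in the required direction between the two sets of leaves. Discard everything not on the resulting path.
\end{proof}

\begin{lemma}\label{cover}
Let $A$ be a nonempty set of occupied vertices and $j_1=\max\{1,\lceil\log_2(m/|A|)\rceil\}$. Let $T'$ be a tree of maximum degree at most $\Delta$, and let $Q\sub V(T')$ be a set of at least $6|A|$ vertices at pairwise distances greater than $4j_1+6$. If at least $|T'|+z$ vertices are free, then $T'$ can be embedded so that every vertex of $A$ is the image of a vertex of $Q$, and all other images are free vertices, safely assigned.
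\end{lemma}

\begin{proof}
For $j\ge j_1$ set $x_j=\lceil m\beta^{-j}\rceil$ and $L_j=2j+3$, and let $j_2$ be the first $j\ge j_1$ with $x_j=1$. Then $x_{j_1}\le|A|$. For $j_1<j\le j_2$ we have $x_{j-1}\le 2m\beta^{1-j}\le 2^{j+1}|A|\beta^{-j/2}$, whence
\begin{equation}\label{marks}
3x_{j-1}\le \tfrac12|Q|\,(4\Delta)^{-j}\Delta^{-4j-7}.
\end{equation}

Call the vertices of $Q$ \emph{marks}. A tree with $q\ge4$ marks has a vertex whose subtree contains between $q/(4\Delta)$ and $q/2$ of them: take the best child of a lowest vertex whose subtree contains more than $q/2$. Cutting repeatedly at such vertices, we partition $V(T')$ into subtrees $T_{j_1},\ldots,T_{j_2}$. The first contains the root, each later one hangs from its predecessor, and $T_j$ has at least $\frac12|Q|(4\Delta)^{j_1-j}$ marks. (By \eqref{marks} there are always at least four marks when we cut.)

In $T_j$ choose a maximal set of marks at pairwise distances greater than $2L_j$. At most one of them is within distance $L_j$ of the root of $T_j$; delete it, and call the remaining set $Q_j$. Then $|Q_{j_1}|\ge|A|+x_{j_1}$, and \eqref{marks} gives $|Q_j|\ge x_{j-1}+x_j$ for $j>j_1$.

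We embed the $T_j$ in order, ensuring that after $T_j$ fewer than $x_j$ vertices of $A$ are uncovered. Consider the $q\in Q_j$ in order of depth, and let $q^*$ be the ancestor of $q$ at distance $L_j$. Extend the embedding to $q^*$ by growing. Since the marks are far apart, nothing after $q^*$ on the path to $q$ has yet been embedded. If this path can safely be embedded, as in Lemma~\ref{link}, with $q$ sent to an uncovered vertex of $A$, do so. Otherwise say that $q$ \emph{fails}. Finally grow the rest of $T_j$.

Suppose $x_j$ vertices of $A$ remain uncovered. By the bounds on $|Q_j|$, at least $x_j$ marks have failed. Since $x_jL_j\le 10m$, Lemma~\ref{link} now gives a safe path of length $L_j$ from the image of $q^*$, for some failed $q$, to an uncovered vertex of $A$. By Lemma~\ref{FP}(a), this path was also safe when $q$ was considered, a contradiction. As $x_{j_2}=1$, we are done.
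\end{proof}

Let $I,O$ be disjoint sets of vertices. A \emph{switch} from $I$ to $O$ is a set of disjoint edges avoiding $I\cup O$, with the following property: for all $X\sub I$ and $Y\sub O$ with $|X|=|Y|$, there is a perfect matching in $G$ directed from $X\cup\{\text{tails of the switch}\}$ to $Y\cup\{\text{heads of the switch}\}$. Adding further disjoint edges to a switch gives a switch. The next lemma is proved in Section~\ref{Switch}.

\begin{lemma}\label{switch}
Let $I,O$ be disjoint sets of at most $g$ occupied vertices, where $\lambda=\log(n/g)$ exceeds a suitable absolute constant. If at most $n/2$ vertices are occupied, then there is a switch from $I$ to $O$ with at most $g\lambda^6$ edges, whose vertices are free and can safely be assigned.
\end{lemma}

\subsection{Algorithm}

A \emph{bundle} is a triple $(A,B,\ell)$, where $A,B$ are disjoint sets of occupied vertices of the same size. This size is its \emph{width}, and $\ell$ is its \emph{order}. Let $S$ be the set of all occupied vertices. A list of bundles $(A_i,B_i,\ell_i)$ is an \emph{absorber} if, for every $Z\sub V\sm S$ of size $z$, the set $S\cup Z$ can be partitioned into paths so that, for each $i$, exactly $|A_i|$ of them have $\ell_i$ vertices and run from $A_i$ to $B_i$, and there are no others. We have no say in how these paths pair $A_i$ with $B_i$. The \emph{mass} of the absorber is $\sum_i|A_i|\ell_i=|S|+z$.

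Set $N_0=2z$, $\lambda_0=\log(n/N_0)$ and $\ell_0=\lceil\lambda_0^{15}\rceil$. Since $C$ is large, so is $\lambda_0$, and
\begin{equation}\label{mass0}
n/C\le N_0\ell_0\le \eps n/(400\Delta^{12}).
\end{equation}

\begin{claim}\label{absorber}
Each of the following can be built, with mass at most $\eps n/100$.

{\rm (a)} For any $k$ with $2\ell_0\le k<\log^{51}n$, an absorber with a single bundle, whose width $N$ and order $\ell$ satisfy $k/6<\ell\le k/2$ and $\ell\ge\log^{15}(n/N)$.

{\rm (b)} An absorber whose bundles all have width one and order between $\log^{30}n$ and $8\log^{50}n$.
\end{claim}

We use a first step and three operations.

\step{First step:} Enlarge $M_1,M_2,M_3$ to disjoint sets $M,A_0,B_0$ avoiding $M_4$, with $|M|=z$ and $|A_0|=|B_0|=N_0$. Let $R=V\sm(M\cup A_0\cup B_0)$. Grow a path of length $\ell_0-3$ out of each vertex of $B_0$, and let $B$ be the set of their ends. The first bundle is $(A_0,B,\ell_0)$.

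\step{Halving:} This replaces one bundle $(A,B,\ell)$ by two. It is applied when the width $N$ and $\lambda=\log(n/N)$ satisfy
\begin{equation}\label{cond}
\lambda\ge\lambda_0,\qquad N\ge\lambda^{20},\qquad \ell\ge\lambda^{15}.
\end{equation}
Set
\[
H=\lceil\lambda^{10}\rceil,\quad g=2\lceil N/(2H)\rceil,\quad u=g\lceil2\lambda\rceil^6,\quad f=\lfloor N\lambda^{-14}\rfloor,\quad r=\lceil4\lambda\rceil .
\]
By adding fewer than $2H$ new paths with $\ell$ vertices, make the width exactly $gH$. Divide $A$ into groups $A_1,\ldots,A_H$ and $B$ into groups $B_1,\ldots,B_H$, each of size $g$.

Every new vertex will be given a \emph{time}, which is its position on the new path containing it. Define $\tau_1=1$ and
\[
\tau_{h+1}=\tau_h+r+1\ \ (1\le h<2H,\ h\ne H),\qquad \tau_{H+1}=\tau_H+\ell+2,\qquad \ell'=\tau_{2H}+1 .
\]
The vertices of $A$ have time $\tau_H+2$, and those of $B$ have time $\tau_H+\ell+1$. To extend a vertex backward or forward to a given time is to grow a path of the corresponding length into or out of it.
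\begin{itemize}
\item[(i)] For each $h\le H$, extend the vertices of $A_h$ backward to time $\tau_h+1$, and let $O_h$ be the set of first vertices of these paths. Extend the vertices of $B_h$ forward to time $\tau_{H+h}$, and let $I_{H+h}$ be the set of last vertices.
\end{itemize}
The remaining steps are done for each of two \emph{colors} $c=1,2$, and the vertices they create have color $c$.
\begin{itemize}
\item[(ii)] For each $h\le H$, take a set $I_h^c$ of $g/2$ fresh vertices with time $\tau_h$, and build a switch $\Sigma^c_h$ from $I^c_h$ to $O_h$. Take a set $O^c_{H+h}$ of $g/2$ fresh vertices with time $\tau_{H+h}+1$, and build a switch $\Sigma^c_{H+h}$ from $I_{H+h}$ to $O^c_{H+h}$. Pad each switch to exactly $u$ edges. For $h\le 2H$, the tails of $\Sigma_h^c$ have time $\tau_h$ and its heads have time $\tau_h+1$.
\item[(iii)] For each $h<2H$, link $u-f$ heads of $\Sigma^c_h$ to distinct tails of $\Sigma^c_{h+1}$ by paths of length $\tau_{h+1}-\tau_h-1$.
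\item[(iv)] Extend backward to time $1$ the vertices of the sets $I^c_h$ and all unlinked tails. Extend forward to time $\ell'$ the vertices of the sets $O^c_{H+h}$ and all unlinked heads.
\end{itemize}
The new bundles are $(A^c,B^c,\ell')$ for $c=1,2$, where $A^c$ and $B^c$ are the sets of vertices of color $c$ with times $1$ and $\ell'$. Each has width
\[
N'=gH/2+u+(2H-1)f .
\]

\step{Doubling:} Halve the bundle. Then link $N'-f$ vertices of $B^1$ to distinct vertices of $A^2$ by paths of length $r$. Grow paths of length $\ell'+r-1$ out of the other $f$ vertices of $B^1$ and into the other $f$ vertices of $A^2$. The result is a single bundle of width $N'+f$ and order $2\ell'+r-1$.

\step{Sorting:} This replaces a bundle of small width $N$ by a bundle of width one. All links here have length $\Theta(\log n)$, and come from Lemma~\ref{link} with $x=1$.

We first describe a \emph{comparator}. Fix an odd $p$ with $2\log n\le p\le 3\log n$. Take a new edge $x_0\to y_0$, and link its ends by a path with the alternating orientation
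\[
x_0\to y_1\leftarrow x_1\to y_2\leftarrow\cdots\leftarrow x_p\to y_0 .
\]
For $1\le i<p$ link $y_i$ to $x_{i+1}$ by a path $P_i$. The $P_i$ and the edges $x_iy_i$ cover the comparator by two paths, from $x_0$ to $y_0$ and from $x_1$ to $y_p$. Since $p$ is odd, the $P_i$ and the edges $x_iy_{i+1}$ (indices modulo $p+1$) cover it by two paths, from $x_0$ to $y_p$ and from $x_1$ to $y_0$.

Let the bundle have starts $a_1,\ldots,a_N$ and ends $e_1,\ldots,e_N$. Fix a sequence of $\binom N2$ transpositions such that every permutation of $[N]$ is the product of a subsequence, as in bubble sort. For each transposition $(i\,j)$ in turn, build a comparator, link $e_i$ and $e_j$ to its $x_0$ and $x_1$, and rename its $y_0$ and $y_p$ as $e_i$ and $e_j$. Finally link $e_i$ to $a_{i+1}$ for each $i<N$. The new bundle runs from $a_1$ to $e_N$. Its order is the old mass $N\ell$ of the bundle plus the number of vertices added, which is $O(N^2\log^2n)$.

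\medskip
For Claim~\ref{absorber}(a), we double the first bundle as long as the resulting order is at most $k/2$. For (b), we double until the order is at least $\log^{30}n$, then halve all bundles repeatedly until their width is less than $\log^{20}n$, and then sort each of them.

\subsection{Analysis}

\begin{proposition}\label{correct}
The first step produces an absorber, and each of the three operations turns an absorber into an absorber.
\end{proposition}

\begin{proof}
For the first step we need, for every set $Z\sub R$ of size $z$, perfect matchings
\begin{equation}\label{hall}
\text{from $A_0$ to $M\cup Z$,\qquad and from $M\cup Z$ to $B_0$.}
\end{equation}
If the first does not exist, Hall's Theorem gives $X\sub A_0$ and $Y\sub M\cup Z$ with $|X|+|Y|>N_0$ and no edge from $X$ to $Y$. By (E2), one of them has size less than $m$. But if $|X|<m$ then $X$ has at least $|X|$ out-neighbors in $M_1$, and if $|Y|<m$ then $Y$ has at least $|Y|$ in-neighbors in $M_2$. Either is a contradiction. The second matching is found in the same way.

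For halving, fix $Z$ and the paths supplied by the old absorber. The $gH$ paths from $A$ to $B$ define a $g$-regular bipartite multigraph on the groups $A_h$ and $B_h$. By K\"onig's Theorem it is a union of $g$ perfect matchings. So we can give the paths colors $1,2$ so that each group meets exactly $g/2$ paths of each color. Let the extensions from (i) inherit these colors, and give the vertices of the old paths consecutive times.

For $h\le H$, use the switch $\Sigma^c_h$ with $X=I^c_h$ and $Y$ the vertices of color $c$ in $O_h$. Use $\Sigma^c_{H+h}$ with $X$ the vertices of color $c$ in $I_{H+h}$ and $Y=O^c_{H+h}$. Take the resulting matchings, the old paths, and all paths built in (i), (iii) and (iv). Every edge taken preserves color and increases time by one. Every vertex has exactly one incoming edge unless its time is $1$, and exactly one outgoing edge unless its time is $\ell'$. So we have the required paths from $A^c$ to $B^c$.

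Doubling is now immediate, since every path from $A^1$ is continued by $\ell'+r-1$ vertices whichever vertex of $B^1$ it reaches, and similarly for paths to $B^2$. For sorting, set the comparators so that the path starting at $a_i$ arrives at the final $e_i$, for each $i$. The last links then join everything into one path.
\end{proof}

\begin{proof}[Proof of Claim~\ref{absorber}]
Under \eqref{cond} we have $1\le f\le u$, and each of $H$, $u$ and $Hf$ is $O(N\lambda^{-4})$. Also $\ell\le\ell'\le\ell+O(\lambda^{11})$. So a halving or doubling multiplies the width by a factor in $[1/2,0.51]$, and multiplies the mass of the bundle by a factor in $[1,1+\lambda^{-2}]$. A doubling multiplies the order by a factor in $[2,3]$.

In particular, $\lambda$ increases by between $1/2$ and $\log2$ at each operation. Hence all halvings and doublings together multiply the mass by at most
\[
\exp\Big(\sum_{i\ge0}(\lambda_0+i/2)^{-2}\Big)\le2 .
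\]

Next we check \eqref{cond}. The inequality $\ell\ge\lambda^{15}$ holds at the start and is preserved by doubling. During the doublings $\ell\le\log^{51}n$ and $N\ell\ge n/C$, so $N\ge\lambda^{20}$. During the later halvings in (b), $\ell\ge\log^{30}n$ and $N\ge\log^{20}n$.

There are at most $2\log n$ rounds of these later halvings, so they leave the order below $4\log^{30}n$. Sorting then adds $O(N^2\log^2n)\le N\ell$ vertices to each bundle. This gives the bounds on orders in (a) and (b). The mass never exceeds $4N_0\ell_0\le\eps n/100$, by \eqref{mass0}.

It remains to see that the construction never gets stuck. Apart from temporary growth, at most $n/100$ vertices are ever occupied. Since $\lambda\le\log(n/g)\le2\lambda$, Lemma~\ref{switch} gives the switches in (ii), with at most $u$ edges each. In (iii) and in doubling we apply Lemma~\ref{link} with $x=f$, as long as more than $f$ vertices on each side are unlinked. This is allowed because each length $L$ used satisfies $L\ge r\ge2\log(n/f)$ and $fL\le N\ell\le n/100$.
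\end{proof}

\subsection{Filling in}

We can now prove the two theorems. In each case the embedding grows until exactly $z$ vertices are free, and these vertices form $Z$.

\step{Pendant paths with $k<2\ell_0$.} Here $T$ has at least $\eps n/(2\ell_0)$ leaves. By \eqref{mass0} we can choose a set $Q$ of at least $6N_0$ parents of leaves, at pairwise distances greater than $10$. Let $T'$ be obtained by deleting one leaf below each vertex of $Q$. Take $M,A_0$ as in the first step, but with $R=V\sm(M\cup A_0)$, and build nothing further.

Apply Lemma~\ref{cover} with $A=A_0$ (so $j_1=1$). Grow the missing leaves at those vertices of $Q$ that were not sent to $A_0$. Exactly $z$ vertices are now free, and the first matching in \eqref{hall} supplies the remaining leaves.

\step{Pendant paths with $2\ell_0\le k<\log^{51}n$.} Build the absorber $(A,B,\ell)$ of Claim~\ref{absorber}(a), with width $N$. Obtain $T'$ by deleting the last $\ell-1$ vertices of each of the given pendant paths, and let $Q$ be the set of their new ends. Then $|Q|\ge\eps n/k\ge6N$. The vertices of $Q$ are at pairwise distances at least $k$, which exceeds $4j_1+6$ because $k>\ell\ge\log^{15}(n/N)$. The number of free vertices is
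\[
n-N\ell+z\ \ge\ n-|Q|(\ell-1)+z\ =\ |T'|+z .
\]
So Lemma~\ref{cover} applies. Grow the missing parts of those pendant paths whose vertex of $Q$ was not sent to $A$. This leaves $z$ free vertices, and the absorber completes the other $N$ pendant paths.

\step{Long bare paths and long cycles.} In the remaining case of Theorem~\ref{T2}, and in Theorem~\ref{T3}, cut the given bare paths or cycles into \emph{pieces} with $\lceil\log^{51}n\rceil$ vertices, ignoring remainders. The pieces contain at least $\eps n/2$ vertices. Build the absorber of Claim~\ref{absorber}(b), and set $L=\lceil2\log n\rceil$.

For each bundle reserve a subpath of a piece, whose number of vertices is the order of the bundle. Keep these subpaths at distance more than $L$ from one another and from the ends of their pieces. A greedy choice can fill more than half of each piece, so there is room for all the bundles.

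Now embed the tree from its root, or each cycle from the first vertex of one of its pieces, starting at a fresh vertex and growing. On arriving $L$ steps before a reserved subpath, use Lemma~\ref{link} to link to the start of its bundle. Then skip the subpath and continue from the end of the bundle. Close each cycle by a link of length $L$. When we finish, exactly $z$ vertices are free, and the absorber supplies the reserved subpaths. \qed

\section{Proof of Lemma \ref{switch}}\label{Switch}

Large trees grown from a few vertices are well connected to each other, by (E2). The problem is to keep these connections after discarding almost all branches. We cannot hope to keep an expander of bounded degree. For example, joining the points of $\{0,1\}^d$ at Hamming distance at most $K\sqrt d$ gives a $C$-expander for suitable $K=K(C)$, yet in every subgraph some coordinate cut is crossed by only an $O(K/\sqrt d)$ fraction of the edges. So we select few \emph{vertices}, and keep all edges between them.

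Let $\lambda$ be large, let $K$ be a large absolute integer, and set
\[
h=\lceil3\lambda\rceil,\qquad s=Kh^2,\qquad \psi=10^{-5}/s .
\]
Let $Q$ be a set of size $t$. Let $\Lambda$ be a bipartite graph whose sides $P^+$ and $P^-$ are divided into blocks $P^+_q$ and $P^-_q$ ($q\in Q$), each of size $D\le e^\lambda$. A \emph{cut} is a pair $(X,Y)$ of disjoint subsets of $Q$ with $|X|,|Y|\ge t/5$ and $|Q\sm(X\cup Y)|\le\psi t$. An edge \emph{crosses} the cut if it joins $P^+_q$ to $P^-_{q'}$ for some $q\in X$ and $q'\in Y$.

\begin{proposition}\label{sparse}
Suppose there is an edge between any two subsets of $P^+$ and $P^-$ of size at least $tD/200$. Then there is a set $U$ of $O(\lambda^2t)$ vertices such that every cut is crossed by an edge of $\Lambda[U]$.
\end{proposition}

\begin{proof}
There are at most $3^t$ cuts. Call a cut \emph{thin} if, after deleting some set of at most $\psi tD$ vertices, the edges crossing it form a graph of maximum degree at most $D$. We treat the two kinds of cut separately.

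\step{Cuts that are not thin.} Put each vertex in $U_0$ independently with probability $\rho=\min\{1,30/(\psi D)\}$. With probability at least $1/2$ we have $|U_0|\le 120t/\psi$. If $\rho=1$ then $\Lambda[U_0]$ crosses every such cut, so assume $\rho<1$.

Fix a cut that is not thin, and let $F$ be a maximal graph of crossing edges with maximum degree at most $D$. Each crossing edge outside $F$ meets a vertex of degree $D$ in $F$. So there are more than $\psi tD$ such vertices, and $|F|\ge\psi tD^2/2$. Let $\mu=|F|\rho^2$ be the expected number of edges of $F$ inside $U_0$. Summing, over ordered pairs of equal or intersecting edges of $F$, the probability that both lie in $U_0$, we get $\overline\Delta\le\mu(1+2D\rho)\le3\mu D\rho$. By Janson's inequality \cite[Theorem 2.18(ii)]{JLR}, the probability that $U_0$ contains no edge of $F$ is at most
\[
\exp(-\mu^2/\overline\Delta)\le\exp\big(-|F|\rho/(3D)\big)\le e^{-5t}.
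\]
As $3^te^{-5t}<1/2$, some $U_0$ of size $O(\lambda^2t)$ deals with all of these cuts.

\step{Thin cuts.} We will show:
\begin{equation}\label{minimax}
\text{for any random thin cut, some edge crosses it with probability at least $1/(2s)$.}
\end{equation}
Given this, apply \eqref{minimax} repeatedly to the uniform distribution on the thin cuts not yet crossed. After $O(st)$ edges have been chosen no thin cut remains. Adding their ends to $U_0$ gives $U$.

Suppose \eqref{minimax} fails for some distribution, and take independent samples $(X_i,Y_i)$, $i\le s$, from it. Let $E_i$ consist of the vertices deleted in the definition of thinness (fixed in advance for each cut), together with all blocks indexed outside $X_i\cup Y_i$. Then $|E_i|\le3\psi tD$. Let $F_i$ be the graph of edges that cross the $i$th cut and avoid $E_i$. It has maximum degree at most $D$.

Call $v\in P^+$ \emph{bad} if, for some $i$, an edge of $F_i$ at $v$ crosses at least $h$ of the other $s-1$ cuts. Given the $i$th cut there are at most $D$ edges to consider, and each crosses $h$ other cuts with probability at most $\binom sh(2s)^{-h}\le2^{-h}$. So $v$ is bad with probability at most $sD2^{-h}<10^{-5}$. By Markov's inequality, with probability more than $0.99$ there are at most $10^{-3}tD$ bad vertices.

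For $q\in Q$ set $\varphi(q)=|\{i:q\in X_i\}|$. For an ordered pair $(q,q')$, the difference $\varphi(q)-\varphi(q')$ is a sum of $s$ independent, identically distributed variables with values in $\{0,\pm1\}$. Since $t/5\le|X_i|\le4t/5$, the probability that such a variable is nonzero averages at least $8/25$ over all pairs. So it is at least $1/10$ for at least a fifth of the pairs.

For each such pair, the variable has mean at least $1/10$ in absolute value or variance at least $0.09$. Chebyshev's inequality in the first case, and the Berry--Esseen theorem in the second, show that $|\varphi(q)-\varphi(q')|>h$ with probability at least $1/2$, provided $K$ is large. Call a pair \emph{far} if this inequality holds. The expected proportion of far pairs is at least $1/10$, so the proportion is at least $1/20$ with probability at least $1/20$.

Fix an outcome with at least $t^2/20$ far pairs and at most $10^{-3}tD$ bad vertices. Let $\alpha$ and $\alpha'$ be the $\lceil t/100\rceil$th smallest and largest values of $\varphi$, counted with multiplicity. Fewer than $t^2/25$ pairs involve a value outside $[\alpha,\alpha']$, so $\alpha'-\alpha>h$.

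Consider the union of the blocks $P^+_q$ with $\varphi(q)\ge\alpha'$, and the union of the blocks $P^-_{q'}$ with $\varphi(q')\le\alpha$. Each has at least $tD/100$ vertices. After removing the bad vertices and all the sets $E_i$, each still has at least $tD/200$. So some edge joins what remains, say from $v\in P^+_q$ to $v'\in P^-_{q'}$. There are more than $h$ indices $i$ with $q\in X_i$ and $q'\notin X_i$. For each of them $q'\in Y_i$, because $v'\notin E_i$, and hence $vv'\in F_i$. Thus $v$ is bad, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{switch}]
We call the edges $e=x_ey_e$ of the switch under construction \emph{nodes}. Define an auxiliary digraph $\mathcal A$ on the nodes and $I\cup O$, in which $e\to e'$ is an arc when $x_e\to y_{e'}$ is an edge of $G$. Here we take $x_v=v$ for $v\in I$ and $y_v=v$ for $v\in O$; no arcs enter $I$ or leave $O$.

Suppose $X\sub I$ is joined to $Y\sub O$ by $|X|=|Y|$ disjoint paths in $\mathcal A$. The edges of $G$ corresponding to their arcs, together with the nodes not on these paths, form the matching required of a switch. So it is enough to arrange that such paths always exist. Paths and trees in $\mathcal A$ correspond to paths and trees with alternating orientation in $G$, so we can grow them, and can link two nodes by using Lemma~\ref{link} with $L$ odd.

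Set $J=\lceil1/\psi\rceil+1$ and $t=2gJ$, so $t=O(g\lambda^2)$. Let $D\ge2$ be the least power of two with $tD\ge200m$. Then $D\le n/g=e^\lambda$.

Take a set $Q$ of $t$ new nodes. From each $q\in Q$ grow, in $\mathcal A$, a complete binary tree directed away from $q$ and another directed toward $q$. Give each $D$ leaves, and call these sets of leaves $P^+_q$ and $P^-_q$. This uses at most $8tD\le n/10$ vertices. By (E2), the arcs from $P^+$ to $P^-$ form a graph $\Lambda$ to which Proposition~\ref{sparse} applies. Keep only the parts of the trees that join $Q$ to $U$, and discard the rest. There remain $O(\lambda^3t)=O(g\lambda^5)$ nodes.

Define a digraph $\mathcal Q$ on $Q$, with $q\to q'$ when there is an arc from $P^+_q\cap U$ to $P^-_{q'}\cap U$. Write $\partial^\pm W$ for the external out- and in-neighborhoods of $W$ in $\mathcal Q$. Since every cut is crossed,
\begin{equation}\label{weak}
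|\partial^\pm W|>\psi t\qquad\text{whenever } t/4\le|W|\le3t/4 .
\end{equation}
Let $W^+$ be a largest set with $|W^+|\le3t/4$ and $|\partial^+W^+|\le\psi|W^+|$, and define $W^-$ likewise. By \eqref{weak}, $|W^\pm|<t/4$.

From each $v\in I$ grow a path of $J$ new nodes in $\mathcal A$. Link all these nodes, of which there are at most $gJ$, to distinct members of $Q\sm W^+$. When $x$ of them remain to be linked, Lemma~\ref{link} provides a link of length $O(\log(n/x))$. So the links contain $O(gJ\log(n/g))=O(g\lambda^3)$ nodes in all. In the same way, grow a path of $J$ nodes into each $v\in O$, and link distinct members of $Q\sm W^-$ to these nodes. The total number of nodes is now at most $g\lambda^6$.

The vertices of $\mathcal A$ fall into disjoint \emph{clusters}. The cluster of $q\in Q$ consists of $q$ and what is left of its two trees. The cluster of $v\in I\cup O$ consists of $v$, its path, and the internal nodes of its $J$ links.

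Let $X\sub I$ and $Y\sub O$ have equal size, and let $S$ be a set of fewer than $|X|$ vertices of $\mathcal A$. By Menger's Theorem it remains to find a path from $X$ to $Y$ avoiding $S$. Let $S_0$ be the set of $q\in Q$ whose clusters meet $S$. At least $|S_0|+1$ members of $X$ have clusters disjoint from $S$. Their links lead to a set $X'\sub Q\sm(W^+\cup S_0)$ with
\[
|X'|\ge J(|S_0|+1)-|S_0|>|S_0|/\psi .
\]
Let $W$ be the set of vertices reachable from $X'$ in $\mathcal Q-S_0$, so that $\partial^+W\sub S_0$. If $|W|\le t/2$, then $|W^+|<|W^+\cup W|\le3t/4$ and
\[
|\partial^+(W^+\cup W)|\le\psi|W^+|+|S_0|\le\psi(|W^+|+|X'|)\le\psi|W^+\cup W| ,
\]
contrary to the choice of $W^+$. So more than half of $Q$ can be reached from $X$ in $\mathcal A-S$. By symmetry, $Y$ can be reached in $\mathcal A-S$ from more than half of $Q$. These two subsets of $Q$ intersect, which gives the desired path.
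\end{proof}

\end{document}
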